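\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Qbar}{\overline{\mathbf Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
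\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}

\begin{document}

\title[Curves meeting special curves]{Curves meeting special curves in
Shimura varieties:\\ Hodge tensors and crystalline Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G18, 14G35; Secondary 11G50, 14F30.}
\keywords{Zilber--Pink conjecture, Shimura curves, Mumford--Tate groups,
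heights, crystalline Frobenius}

\begin{abstract}
Let $S$ be a Shimura variety of abelian type and of dimension at least
three, not uniformized by a Lie ball. We prove that a Hodge generic
curve in $S$, defined over $\Qbar$, meets the union of all special
curves in only finitely many points. This is the case of the
Zilber--Pink conjecture for curves that comes next after
Andr\'e--Oort. There is no condition at the boundary, and the special
curves need not be defined by endomorphisms. For example, a Hodge
generic curve in $\cA_4$ contains only finitely many fourfolds of
Mumford type. The main step bounds the height of an intersection point
by a power of its degree. We do not settle the case of Lie balls.
\end{abstract}
\maketitle

\section{Introduction}

The Mumford--Tate group $\MT(A)$ of a complex abelian variety $A$ acts
on $H(A)=H^1(A,\Q)$. Its Lie algebra $\fh(A)$ is a Hodge structure with
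types $(1,-1)$, $(0,0)$ and $(-1,1)$. The integer
\[
 \delta(A)=\dim\fh(A)^{1,-1}
\]
is the dimension of the smallest special subvariety through the moduli
point of $A$. It is zero exactly when $A$ has complex multiplication,
which we abbreviate to CM.

Let $S$ be a connected component of a Shimura variety. A curve in $S$
is Hodge generic if it lies in no proper special subvariety. The
Zilber--Pink conjecture \cite[Conjecture~1.3]{Pink} predicts that such
a curve has only finitely many points on special subvarieties of
codimension at least two. For special points this is the Andr\'e--Oort
conjecture, known in abelian type by \cite{Tsi}. This paper concerns
the next case, that of special curves.

Habegger and Pila proved the conjecture for asymmetric curves in
$Y(1)^n$ \cite[Theorem~1]{HP12}. Daw and Orr applied Andr\'e's
$G$-function method to curves with a suitable degeneration \cite{DO}.
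Daw, Orr and Papas \cite{DOP} used $G$-functions centered at an
interior point, under a restriction on the supersingular places. That
restriction was recently removed in two varieties of dimension three.
The conjecture for curves over $\Qbar$ is proved for $\cA_2$ in a
manuscript of OpenAI \cite{OAI} and its companions, and for $Y(1)^3$ by
Papas \cite[Theorem~1.1]{Papas}. In both varieties every special curve
is defined by endomorphisms, and the proofs use the traces of these
endomorphisms after reduction.

We treat all Shimura varieties of abelian type outside one series.
A \emph{Lie ball} is the Hermitian symmetric domain of
$\mathrm{SO}(2,n)$, with $n\ge3$.

\begin{theoremA}
Let $S$ be a connected component of a Shimura variety of abelian type.
Suppose that $\dim S\geq3$ and that the symmetric domain of $S$ is not
a Lie ball. Let $C\subset S$ be an irreducible Hodge generic curve
defined over $\Qbar$. Then only finitely many points of $C$ lie on
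special subvarieties of dimension at most one.
\end{theoremA}

The domain may be reducible and the curve may be complete. The special
curves range over all quaternion algebras, over all totally real
fields, with any fixed CM part. They include the curves of Mumford
\cite{Mum} in $\cA_4$, whose general point has endomorphism ring $\Z$.
The Siegel case takes the following form.

\begin{theoremB}
Let $g\geq3$, and let $C\subset\cA_g$ be an irreducible Hodge generic
curve over $\Qbar$. Then $\delta(A)\geq2$ for all but finitely many
points $A$ of $C$. In particular, for $g=4$, only finitely many points
of $C$ are of Mumford type.
\end{theoremB}

Both statements come from a height bound. Let $\cA\to C$ be a
nonisotrivial principally polarized abelian scheme over a smooth
geometrically connected curve over a number field $K$. Write $X$ for
the symmetric domain of its generic Mumford--Tate group, and $h$ for a
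Weil height on $C$ attached to a divisor of positive degree.

\begin{theoremC}
Suppose that $X$ is not a disc, a product of two discs, or a Lie ball.
There is a constant $c$ such that
\[
 h(s)\leq c\,[K(s):K]^c
\]
for every $s\in C(\Qbar)$ with $\delta(\cA_s)\leq1$.
\end{theoremC}

The proof has two parts. If the moving part of the cohomology shares a
constituent, after taking tensor powers, with an abelian variety of
small height, we use the ampleness of the Hodge bundle. This extends
the comparison of heights in \cite{HP12}. Otherwise $X$ is a tube
domain, and the special curve is the diagonal of a maximal polydisc.

In the second part we use three things from \cite{OAI}. These are its
interpolation theorem, the idea of comparing a point with its Frobenius
conjugate, and the use of the toric part at places of bad reduction.
The interpolation theorem is stated below as Theorem~\ref{thm:interp}.
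It is the only result we need that is so far available only as a
preprint. From \cite{Papas} we take the device of first setting aside
the places at which one fixed relation holds.

Three further steps make the argument work for general groups. We
replace endomorphisms by the Casimir tensor of the noncompact factor of
$\fh(\cA_s)$, and never need its pairings in characteristic $p$ to be
rational. We obtain the fixed relation from three commuting copies of
$\slt$. Finally, weak admissibility provides, at each place, an element
of the Weil group that moves the Hodge line.

Section~\ref{sec:tensors} bounds the Hodge tensors of a single abelian
variety. Section~\ref{sec:family} divides the points into three kinds,
and Section~\ref{sec:slopes} treats the first two.
Sections~\ref{sec:diagonal} and~\ref{sec:local} construct the relations
for the third kind. Theorem~C is proved in Section~\ref{sec:height}.
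Section~\ref{sec:finite} deduces Theorems~A and~B and describes what
remains for Lie balls.

\section{Hodge tensors and Frobenius}\label{sec:tensors}

We regard $\Qbar$ as a subfield of $\C$. Given $d,h\geq2$, a quantity
is \emph{polynomially bounded} if it is at most $c(dh)^c$. In this
section constants depend only on dimensions and tensor degrees. Later
they may also depend on the family and on other fixed data.

\subsection{Realizations}

Let $A$ be a principally polarized abelian variety of dimension $g$
over a number field $L$, with rational $3$-torsion. A \emph{Hodge
tensor} is a rational Hodge class in some $\End(H(A))^{\otimes n}$. It
is \emph{integral} if it lies in $\End(H^1(A,\Z))^{\otimes n}$. Extend
the pairing $\langle x,y\rangle=\tr(xy)$ to tensor powers. The Hodge
norm of a Hodge tensor satisfies
$\|\theta\|^2=\langle\theta,\theta^\dagger\rangle$, where $\dagger$ is
the adjoint for the polarization. If the pairing is nondegenerate on a
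Lie subalgebra $\fa$, with dual bases $(x_i)$ and $(x^i)$, put
\[
 \Cas(\fa)=\sum_i x_i\otimes x^i .
\]

Hodge tensors are absolute Hodge classes \cite[Theorem~2.11]{Del}. Thus
they have algebraic de Rham realizations, and their conjugates are
Hodge tensors on the conjugate varieties. Conjugation preserves
integrality and the norm. The Galois group of $L$ acts on the lattice
of integral Hodge tensors through a finite group. This action is
trivial modulo $3$, hence trivial. The de Rham realizations are
therefore defined over $L$, and Galois acts on the Tate modules through
$\MT(A)$. We use the same letter for a $\Qbar$-linear combination of
Hodge tensors and for its de Rham realization.

Let $v:\Qbar\to\Qbar_p$ be an embedding at which $A$ has potentially
good reduction. Let $\mathbf D$ be the first crystalline cohomology of
the reduction, with scalars extended to $\Q_p^{\mathrm{ur}}$, and let
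$\mathrm{Fr}$ be its Frobenius. Berthelot and Ogus \cite[\S\S2,~4]{BO}
identify $H^1_{\dR}(A)\otimes_v\Qbar_p$ with
$\mathbf D\otimes\Qbar_p$. An element $w$ of degree $k$ in the Weil
group of $\Q_p$ then acts by the $w$-semilinear map
\[
 \rho(w)=\mathrm{Fr}^k\otimes w .
\]
We use two facts at such an embedding.
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item\label{H1} Every Hodge tensor lies in a tensor power of
$\End(\mathbf D)$ and is fixed by $\mathrm{Fr}$. Hence it is fixed by
every $\rho(w)$.
\item\label{H2} An integral Hodge tensor is integral for the lattice
given by the de Rham cohomology of the abelian scheme extending $A$.
\end{enumerate}
The first is the theorem of Blasius and Wintenberger \cite{Bla}, by
which the $p$-adic comparison matches the \'etale and de Rham
realizations. The second follows from it, since the de Rham lattice is
obtained from the $p$-adic Galois lattice by a tensor functor. See
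\cite[Theorems~1.2.1 and~1.4.2]{Kis}, or \cite[\S\S4,~14]{BMS} for all
$p$.

\subsection{The size of Hodge tensors}

The next statement extends the endomorphism estimate of Masser and
W\"ustholz. An extension to integral Hodge tensors also appears in
\cite{Lik}. We give a proof of the form needed here. Write $h_F$ for
the stable Faltings height.

\begin{proposition}\label{prop:size}
Suppose that $[L:\Q]\leq d$ and $h_F(A)\leq h$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\fa$ be $\fh(A)$ or a simple ideal of
$\fh(A)^{\der}_{\Qbar}$. Some polynomially bounded positive integer
multiple of $\Cas(\fa)$ has algebraic integer coordinates in an
integral Betti basis.
\item For fixed $n$, the space of Hodge tensors of degree $n$ has a
basis of integral tensors of polynomially bounded norm.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\Lambda=H_1(A,\Z)$, and identify its endomorphisms with those of
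$H^1(A,\Z)$ by the polarization. Let $\cR$ be the commutant of
$\End(A)$ in $\End(\Lambda)$. By the double commutant theorem,
$\cR_\Q$ is the linear span of $\MT(A)$.

By \cite{MW94,GR}, the algebra $\End(A)_\Q$ has a basis of
endomorphisms $e_i$ of polynomially bounded norm. The integral operator
$\sum\ad(e_i^\dagger)\ad(e_i)$ is positive semidefinite for the Hodge
metric, with kernel $\cR_\Q$. The projector onto its kernel has
denominator dividing the product of its nonzero eigenvalues. This
projector is also orthogonal for the trace pairing, which is unimodular
on $\End(\Lambda)$. Hence $n_1\cR^\vee\subset\cR$ for a polynomially
bounded $n_1$, where $\cR^\vee$ is the dual lattice.

Let $\cR_G\subset\cR\otimes\widehat\Z$ be the closed span of the Galois
image. We claim that $n_2\cR\subset\cR_G$ for a polynomially bounded
$n_2$. Under left multiplication, $\cR\subset\End(\Lambda)\simeq
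\Lambda^{2g}$ is the homology of an abelian subvariety
$B\subset A^{2g}$. For $m\geq1$, the lattice
\[
 \cR_m=\cR\cap(\cR_G+m\cR\otimes\widehat\Z)
\]
has Galois stable completion, and so defines an abelian variety $B_m$
isogenous to $B$ over $L$. The isogeny estimate \cite{MW95,GR}, applied
to $A^{2g}$, and the lower bound for Faltings heights give
$h_F(B)\ll h+\log d$. Applied to $B$, the estimate gives an isogeny
$B\to B_m$ whose degree $k$ is polynomially bounded, uniformly in $m$.
On homology it commutes with left multiplication by $\cR$, so it is
right multiplication by some $r$. Since $1\in\cR_m$, we have
$k\in\cR r$, and therefore $k\cR\subset\cR r\subset\cR_m$. One value of
$k$ occurs for infinitely many factorials $m$. This proves the claim.

The function $(\gamma,\gamma')\mapsto
\langle\Cas(\fa),\gamma\otimes\gamma'\rangle$ on $\MT(A)^2$ is
invariant under simultaneous conjugation. By Vinberg's theorem
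\cite{Vin}, such a function is integral over the algebra generated by
the traces of words in $\gamma^{\pm1}$ and $\gamma'^{\pm1}$. The group
$\MT(A)_{\Qbar}$ is reductive and is generated by cocharacters with
weights $0$ and $1$. It therefore lies in one of finitely many
conjugacy classes in $\mathrm{GL}_{2g}$. So one integer $n_0=n_0(g)$
clears the denominators of this function on every $\ell$-adic Galois
image. Thus $n_0n_2^2\Cas(\fa)$ pairs integrally with $\cR\otimes\cR$.
Since $\fa\subset\cR_{\Qbar}$, the tensor $n_0n_1^2n_2^2\Cas(\fa)$ is
integral. This proves (i).

The Casimir operator of $\fh(A)$ on $\End(\Lambda_\Q)^{\otimes n}$ is
semisimple, with eigenvalues in a fixed finite set. Its kernel is the
space of Hodge tensors, because the trace form is positive definite on
cocharacters. By (i), the projector onto the kernel has polynomially
bounded denominator. The lattice of integral Hodge tensors therefore
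has polynomially bounded discriminant for the positive definite
integral form $\|\theta\|^2$. Minkowski's second theorem gives (ii).
\end{proof}

\subsection{Abelian varieties on special curves}

Suppose now that $\delta(A)=1$. No $\Q$-simple ideal of $\fh(A)^{\der}$
is of type $(0,0)$. Hence $\fh(A)^{\der}$ is $\Q$-simple, and over
$\Qbar$ it is a sum of copies of $\slt$. Exactly one of these is not of
type $(0,0)$. We denote it by $\fs(A)$. Its de Rham realization is the
ideal generated by the line $\Fil^1\fh(A)$, and so is compatible with
conjugation of $A$.

Since $H(A)$ has only two Hodge types, $\fs(A)$ acts through trivial
and two-dimensional modules. On the sum of the latter, a semisimple
element of $\fs(A)$ induces the Hodge decomposition. If $A$ has CM, we
put $\fs(A)=0$.

\begin{lemma}\label{lem:structure}
Let $A$ be as in Proposition~\ref{prop:size}, with $\delta(A)=1$.
\begin{enumerate}[label=\textup{(\roman*)}]
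\item If $\fh(A)^{\der}\simeq\slt(\Q)$, then $A$ is isogenous to
$E^m\times B$, where $E$ is a non-CM elliptic curve and $B$ is zero or
has CM. Otherwise $A$ has potentially good reduction everywhere.
\item One can write $\Cas(\fs(A))=\sum_jc_j\theta_j$, with boundedly
many terms. Here the $\theta_j$ are integral Hodge tensors of
polynomially bounded norm, and the $c_j$ are algebraic numbers of
logarithmic height $O(\log dh)$. In the first case of \textup{(i)}, one
may take each $\theta_j$ of the form $e\otimes e'$ or
$(e\otimes e')\sigma$, where $e,e'\in\End(A)$ and $\sigma$ exchanges
the factors of $H(A)^{\otimes2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $H(A)=(\Q^2\otimes U)\oplus H'$, with $\slt$ acting
trivially on $U$ and $H'$. The rational Hodge structure $U$ has a
single Hodge type, and $H'$ has commutative Mumford--Tate group. This
gives the decomposition. In every other case the adjoint group of
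$\MT(A)$ comes from a quaternion division algebra, and is anisotropic
over $\Q$. Morita's conjecture, proved in \cite{Lee}, then gives
potentially good reduction.

For (ii), take the basis of Proposition~\ref{prop:size}(ii). The
conjugates of $\Cas(\fs(A))$ under the Galois action on coefficients
are the Casimir tensors of the simple ideals. Each has Hodge norm
$\sqrt3$. By Proposition~\ref{prop:size}(i), the numbers
$\langle\Cas(\fs(A)),\theta_j^\dagger\rangle$ therefore have height
$O(\log dh)$. Inverting the Gram matrix of the $\theta_j$ gives the
same bound for the $c_j$.

In the first case of (i), the Casimir tensor acts on
$(H(E)\otimes\Q^m)^{\otimes2}$ as a combination of the identity and the
exchange of the two factors $H(E)$. This exchange is
$\sum_{a,b}(e_{ab}\otimes e_{ba})\sigma$, where the $e_{ab}$ are matrix
units in $\End(E^m)$. We may thus apply the same argument to an
independent set of tensors of the stated form.
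\end{proof}

\begin{lemma}\label{lem:move}
Suppose that $\delta(A)=1$ and that $A$ has potentially good reduction
at $v$. There is an element $w$ of the Weil group of $\Q_p$ such that
$\rho(w)$ does not preserve the line $\Fil^1\fs(A)$.
\end{lemma}

\begin{proof}
Suppose that every $\rho(w)$ preserves this line. Stability under
inertia shows that it descends to a line in $\End(\mathbf D)$, and this
line is stable under $\mathrm{Fr}$. It lies in $\Fil^1$, so its slope
is at least one by weak admissibility. Let $\pi$ be the Frobenius
endomorphism of the reduction over a sufficiently large finite field.
Conjugation by $\pi$ then acts on the line by a nonunit.

By \ref{H1}, $\pi$ belongs to the de Rham realization of $\MT(A)$. It
normalizes $\Fil^1\fh(A)$, so it lies in the parabolic subgroup that
preserves the Hodge filtration. A multiple of $\pi$ therefore lifts to
an endomorphism of $A$ \cite[Theorem~3.15]{BO}. But endomorphisms
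commute with $\fh(A)$, so $\pi$ acts trivially on the line. This is a
contradiction.
\end{proof}

\section{The three kinds of points}\label{sec:family}

We return to the family $\cA\to C$ of Theorem~C. We may enlarge $K$,
pass to a finite cover, and remove finitely many points. We may thus
assume that $\cA$ has a level-three structure, that the local
monodromies are unipotent, and that the Zariski closure $M$ of the
monodromy group is connected. We also assume that $\cA$ extends to a
semi-abelian scheme over a regular proper model $\mathcal C$ of the
completed curve $\overline C$ \cite{FC}.

The de Rham bundle $\cH$ extends to $\mathcal C$ as the Lie algebra of
the canonical vector extension of the dual semi-abelian scheme
\cite{MM,FC}. This gives a lattice in each fiber $\cH_s$. The lattice
is stable under $\End(\cA_s)$ and is the usual one at places of good
reduction. It meets $\Fil^1$ in the invariant differentials of the
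semi-abelian model.

For $s\in C(\Qbar)$, put $d=\max(2,[K(s):K])$ and $h=\max(2,h(s))$, so
that $h_F(\cA_s)\ll h$. We write $\fh_s$, $\fs_s$ and $\delta(s)$ for
the objects attached to $\cA_s$.

Let $\fg$ be the Lie algebra of the generic Mumford--Tate group, and
let $\fm$ be that of $M$. By Andr\'e's theorem
\cite[\S5, Theorem~1]{And}, $\fm$ is an ideal of $\fg^{\der}$. Write
\[
 \fg^{\der}=\fm\oplus\fg',\qquad X=X_M\times X'.
\]
The variation $\fg'$ is constant, by the theorem of the fixed part.
Hence $\fh_s$ surjects onto $\fg'$ for every $s$.

Let $\fn$ be the sum of the simple ideals of $\fm_\C$ that are not of
type $(0,0)$. The Gauss--Manin connection has regular singularities, so
$\fm$ is the Lie algebra of its differential Galois group. Thus $\fm$
and $\fn$ define flat subbundles of $\End(\cH)$ over $\Qbar$,
compatibly with conjugation of the family. Put
\[
 \cH^+=\fn\cH,\qquad \cE=\Fil^1\cH^+ .
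\]
The bundle $\cH^+$ is a real flat summand of $\cH$, and its complement
is killed by $\fn$.

\begin{definition}
Let $\delta(s)\leq1$. The point $s$ is of the \emph{first kind} if
$\fs_s$ kills a nonzero vector of $\cH_s^+$. If not, it is of the
\emph{second kind} when $\fg'\neq0$, and of the \emph{third kind} when
$\fg'=0$.
\end{definition}

\begin{lemma}\label{lem:polydisc}
Suppose that $s$ is of the third kind, and let $n$ be the rank of $X$.
Then $X$ is of tube type, and $\fs_s$ is the diagonal in a sum of $n$
commuting copies of $\slt$ in $\fn_s$. It projects nontrivially to
every simple ideal of $\fn_s$.
\end{lemma}

\begin{proof}
Since $\fg'=0$, we have $\fs_s\subset\fn_s$. Choose a standard triple
$(e_+,e_0,e_-)$ in $\fs_s$ such that $e_0$ induces the Hodge
decomposition of $\cH_s^+$. As $\fn_s$ acts faithfully on this space,
$\ad e_0$ induces the Hodge decomposition of $\fn_s$. This proves the
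last assertion. It also gives $[\fn_s^{0,0},e_+]=\fn_s^{1,-1}$, so
$e_+$ lies in the dense orbit of the Levi subgroup.

By \cite{RRS}, we may then write $e_+=\sum_{i=1}^ne_{i,+}$, where the
$e_{i,+}$ are root vectors for a maximal set of strongly orthogonal
noncompact roots. They belong to commuting triples
$(e_{i,+},e_{i,0},e_{i,-})$. The element $e_0-\sum e_{i,0}$ is
semisimple. It lies in both the kernel and the image of $\ad e_+$, so
it is also nilpotent. Hence $e_0=\sum e_{i,0}$, which is the criterion
for tube type. Since $e_+$ and $e_0$ determine $e_-$, we have
$e_-=\sum e_{i,-}$.
\end{proof}

The tube domains of rank at most two are the disc, the product of two
discs, and the Lie balls. Under the hypothesis of Theorem~C, a point of
the third kind can therefore exist only if $n\geq3$.

\section{Slopes of the Hodge bundle}\label{sec:slopes}

The first two kinds of points are treated by comparing arithmetic
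degrees. All degrees are normalized by the degree of the number field.

The Hodge bundle on $\overline C$ is the sum of an ample bundle and a
bundle that is flat for the Gauss--Manin connection
\cite[Proposition~4.10]{Kol}. A flat subbundle contained in $\Fil^1$ is
stable under $\fm$. It is thus killed by $\fm^{-1,1}$, and hence by
$\fn$. So $\cE$ is a quotient of the ample summand, and is itself ample
on $\overline C$.

\begin{lemma}\label{lem:slope}
Let $B$ be a principally polarized abelian variety of bounded
dimension, defined over a field of polynomially bounded degree, with
$h_F(B)\ll(dh)^{1/2}$. Suppose that, for some bounded $r\geq1$, a
morphism of Hodge structures
\[
 \theta:H(\cA_s)^{\otimes r}\longrightarrow H(B)^{\otimes r}
\]
is nonzero on $\cE_s^{\otimes r}$. If $r>1$, suppose also that $\cA_s$
and $B$ have potentially good reduction everywhere. Then $h\ll d$.
\end{lemma}

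\begin{proof}
Apply Proposition~\ref{prop:size} to $\cA_s\times B$. We may assume
that $\theta$ is integral, of polynomially bounded norm. It maps
$\cE_s^{\otimes r}$ into $\omega_B^{\otimes r}$, where $\omega_B$ is
the space of invariant differentials of $B$. This map is integral at
every finite place. For $r=1$ it comes from a homomorphism, and for
$r>1$ we use \ref{H2}. At each archimedean place its norm is at most
$\|\theta\|$.

The maximal slope of $\omega_B$ is $O(\max(1,h_F(B)))$, by a bound of
Bost; see \cite{Gau}. The same then holds for $\omega_B^{\otimes r}$.
Let $Q$ be the quotient of $\cE_s^{\otimes r}$ by the kernel of
$\theta$, and let $k\geq1$ be its rank. The slope inequality gives
\[
 \widehat{\deg}\,Q\ll(dh)^{1/2}.
\]

On the other hand, $\det Q$ is a quotient of the fiber of the ample
bundle $\bigwedge^k(\cE^{\otimes r})$. A fixed symmetric power of this
bundle remains globally generated after twisting by the inverse of an
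ample line bundle. Hence there is a fixed $\epsilon>0$ with
\[
 \widehat{\deg}\,Q\geq\epsilon h-O(\log h).
\]
The error term accounts for the logarithmic singularities of the Hodge
metric \cite{Sch}. The two inequalities give $h\ll d$.
\end{proof}

\begin{proposition}\label{prop:firsttwo}
Points of the first and second kinds satisfy $h\ll d$.
\end{proposition}

\begin{proof}
Let $s$ be of the first kind. The vectors of $\cH_s^+$ killed by
$\fs_s$ form a real $\MT(\cA_s)$-submodule. Each of its irreducible
constituents has a single Hodge type. After complex conjugation if
necessary, we obtain a constituent $V$ contained in $\cE_s$. Put
$r=\dim V$, and let $\chi$ be the character by which $\MT(\cA_s)$ acts
on $\det V\subset\cE_s^{\otimes r}$.

Let $F$ be generated by $\sqrt{-1}$ and all conjugates of the center of
$\End(\cA_s)_\Q$. It is a Galois CM field of bounded degree, and its
discriminant $\Delta_F$ is polynomially bounded by
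Proposition~\ref{prop:size}. The isomorphism class of $V$ is determined
by the action of that center, so $\chi$ is defined over $F$. For
$\sigma\in\operatorname{Gal}(F/\Q)$, let $(f(\sigma),r-f(\sigma))$ be
the Hodge type of $\sigma\chi$. Then $0\leq f\leq r$, and complex
conjugation replaces $f$ by $r-f$. So $f$ is a sum of $r$ indicator
functions of CM types.

Let $B_1$ be a product of abelian varieties with CM by the maximal
order of $F$, one for each CM type. Give $B=(B_1\times B_1^\vee)^4$ a
principal polarization. Irreducible CM Hodge structures are classified
by the Galois orbits of such functions $f$. The structure attached to
$\chi$ therefore occurs in $H(B)^{\otimes r}$, and there is a morphism
$\theta$ that is nonzero on $\det V$.

The theory of complex multiplication defines $B$ over a field of degree
$|\Delta_F|^{O(1)}$. The averaged Colmez formula \cite{AGHM,YZ} gives
$h_F(B)\ll_\epsilon|\Delta_F|^\epsilon$ for every $\epsilon>0$, as in
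\cite[\S3]{Tsi}. If $\cA_s$ does not have potentially good reduction
everywhere, then $V$ comes from the CM factor in
Lemma~\ref{lem:structure}(i), and $r=1$. So Lemma~\ref{lem:slope}
applies.

Now let $s$ be of the second kind. Fix one point $s_1$ of that kind,
and put $B=\cA_{s_1}$. The projection $\fh_s^{\der}\to\fg'$ is an
isomorphism, since it is onto and the source is $\Q$-simple. The
projection of $\fs_s$ to $\fn_s$ is nonzero. Otherwise $\fs_s$ and
$\fn_s$ would commute and act nontrivially on a common constituent of
$\cH_s^+$, which would then have three Hodge types.

Thus $\fm_s$ contains a Hodge substructure isomorphic to $\fg'$. Its
$\Fil^1$ is a line, which the polarization places in
$\cE_s^{\otimes2}$. The constant structure $\fg'$ also lies in
$\End(H(B))$. We obtain the required morphism with $r=2$. If
$\fg'\not\simeq\slt(\Q)$, both varieties have potentially good
reduction everywhere. If $\fg'\simeq\slt(\Q)$, the elliptic curves
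attached to $s$ and $s_1$ by Lemma~\ref{lem:structure}(i) have the same
adjoint Hodge structure, and are isogenous. We may then take $r=1$. In
both cases Lemma~\ref{lem:slope} applies.
\end{proof}

\section{The diagonal of a polydisc}\label{sec:diagonal}

In this section we work in the fiber at a point of the third kind,
assume that $X$ has rank at least three, and omit the point from the
notation. Grouping the summands in Lemma~\ref{lem:polydisc}, we write
$\fs$ as the diagonal in
\[
 \fs_1\oplus\fs_2\oplus\fs_3\subset\fn,\qquad \fs_i\simeq\slt .
\]
Choose a compact real form of $\fm_\C$ that contains the standard
compact forms of the three summands. Put $t=\Cas(\fs)$, and let $N$ be
its stabilizer in $M$. Then $N$ is the normalizer of $\fs$. The tensor
$t$ is real for the compact form, so its orbit $Mt$ is closed. For
$b\in Mt$, let $\fs(b)$ be the subalgebra with Casimir tensor $b$.

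\begin{lemma}\label{lem:stabilizer}
Let $b\in Mt$, and put $\vartheta(\gamma)=\langle t,\gamma b\rangle$
for $\gamma\in M$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The stabilizer of $\vartheta$ under left translation is $N$. Its
stabilizer under right translation is the stabilizer of $b$.
\item The largest normal subgroup of $M$ contained in $N$ is the kernel
of $M\to\Int(\fn)$. In particular $\vartheta$ is not constant.
\item An automorphism of $\fn$ that normalizes the image of $N$ in
$\Int(\fn)$ preserves $\fs$.
\end{enumerate}
\end{lemma}

\begin{proof}
The span of $Mt$ is real for the compact form, so the pairing is
nondegenerate on it. This proves (i).

A nontrivial normal subgroup of $\Int(\fn)$ contains a simple factor.
If that factor normalized $\fs$, its Lie algebra would be $\fs$. Since
$\fs$ projects nontrivially to every factor, we would have $\fn=\fs$.
This contradicts the assumption on the rank, and proves (ii).

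For (iii), the image of $N$ has Lie algebra $\fs\oplus\fz$, where $\fz$
is the centralizer of $\fs$ in $\fn$. Suppose that the automorphism
carries $\fs$ to $\fs^*\neq\fs$. Then $\fs^*$ is a simple ideal of
$\fz$, normalized by $N$. The algebra $\fz$ is the sum of its
intersections with the simple ideals of $\fn$. So $\fs^*$, and hence
$\fs$, lies in one simple ideal, and $\fn$ is simple. For the
irreducible tube domains of rank $n\geq3$, the pair $(\fn,\fz)$ is
\[
 (\mathfrak{sp}_{2n},\mathfrak{so}_n),\quad
 (\mathfrak{sl}_{2n},\mathfrak{sl}_n),\quad
 (\mathfrak{so}_{4n},\mathfrak{sp}_{2n}),\quad\text{or}\quad
 (\mathfrak e_7,\mathfrak f_4).
\]
Only $\mathfrak{so}_3$ and $\mathfrak{so}_4$ have an ideal isomorphic
to $\slt$. In $\mathfrak{sp}_6$ all automorphisms are inner, and $\fs$
and $\mathfrak{so}_3$ act differently on the standard module. In
$\mathfrak{sp}_8$, the group $\mathrm O_4$ centralizes $\fs$ and
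exchanges the two ideals of $\mathfrak{so}_4$. Neither ideal is then
normalized by $N$. Both cases are therefore impossible.
\end{proof}

We now construct the polynomial that gives the fixed relation.

\begin{proposition}\label{prop:P}
There is a polynomial $P$ over $\Qbar$, not identically zero on $Mt$,
with the following property over every algebraically closed extension
of $\Qbar$. One has $P(b)=0$ whenever $b\in Mt$ satisfies one of these
conditions.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Some automorphism of $\fn$ preserves $\fs$ and $\fs(b)$, and is
not the identity on $\fs$.
\item There are nonzero nilpotent elements $x\in\fs$ and $y\in\fs(b)$
with $xy=0$ in $\End(\cH)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $a_1,a_2,a_3\in\mathrm{SU}(2)$ in general position. Precisely,
the images of $a_1a_2^{-1}$, $a_1a_3^{-1}$ and $a_2a_3^{-1}$ in
$\mathrm{SO}(3)$ should have distinct nonzero angles, and the first two
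should have trivial common centralizer in $\mathrm{PGL}_2(\C)$. Let
$b_*=(a_1,a_2,a_3)t$. We first show that $b_*$ satisfies neither
condition.

By Goursat's lemma, $\fs$ and $\fs(b_*)$ generate
$\fs_1\oplus\fs_2\oplus\fs_3$. An automorphism preserving both thus
permutes the summands, by a permutation $\sigma$. Since it preserves
the diagonal, it acts on each summand through the same element
$c\in\mathrm{PGL}_2(\C)$. Since it preserves $\fs(b_*)$, we have
\[
 c\,a_ia_j^{-1}c^{-1}=a_{\sigma i}a_{\sigma j}^{-1}
 \quad\text{in }\mathrm{PGL}_2(\C).
\]
The condition on the angles gives $\sigma=1$, and then $c=1$. So (a)
fails.

Every constituent of $\cH^+$ under the three summands is the standard
module of one of them, and each of the three occurs. If $xy=0$ as in
(b), the matrices $a_ia_j^{-1}$ therefore have a common eigenline.
Being unitary, they commute, contrary to their choice. So (b) fails.

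Condition (b) is closed, because the nilpotent lines in $\fs$ and
$\fs(b)$ form projective curves. Hence some polynomial $P_1$ over
$\Qbar$ vanishes where (b) holds and is nonzero at $b_*$.

For (a), let $J$ be the stabilizer of $\fs$ in $\Aut(\fn)$, and let
$J_c$ be its intersection with the compact form. This subgroup is
Zariski dense in $J$. The stabilizer of $b_*$ in $J_c$ acts trivially
on $\fs$. So any vector of $\fs$ is the value at $b_*$ of a continuous
equivariant map $J_cb_*\to\fs$. The orbit $J_cb_*$ consists of real
tensors. We may therefore approximate this map by a polynomial map and
average over $J_c$.

In this way we obtain $J$-equivariant polynomial maps
$T_1,T_2,T_3:\fn\otimes\fn\to\fs$ whose values at $b_*$ form a basis.
The space of equivariant maps is defined over $\Qbar$, so they may be
chosen over $\Qbar$. An automorphism as in (a) fixes $b$, and hence
fixes each $T_i(b)$. These vectors are then linearly dependent. We may
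take $P=P_1\det(T_1,T_2,T_3)$.
\end{proof}

\section{Local relations}\label{sec:local}

For a point $s$ of the third kind, put $t_s=\Cas(\fs_s)$. Two such
points have the same \emph{type} if parallel transport carries the
tensor of one into the $M$-orbit of the tensor of the other. There are
finitely many types, since $\fm_\C$ has finitely many conjugacy classes
of subalgebras $\slt$. We fix a point $s_0$ of the third kind, called
the center, and consider only points of its type. Write $t_0$ and
$\fs_0$ for its tensor and its algebra. Let $P$ be the polynomial of
Proposition~\ref{prop:P} at $s_0$.

The closed orbit $Mt_0$ is cut out by a finite-dimensional $M$-module
of polynomials. This module extends to a flat algebraic bundle over
$\Qbar$. We obtain a closed subvariety $\cO$ of the total space of
$\End(\cH)^{\otimes2}$, stable under parallel transport, with fiber
$Mt_0$ at $s_0$. It contains every $(s,t_s)$ under consideration.

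Shrink $C$ around $s_0$ so that it has affine coordinates
$y=(y_1,\ldots,y_k)$ and $\cH$ has a frame. Choose a regular function
$x$ that is a local parameter at $s_0$. Let $y(a)$ be the expansion of
the coordinates in $a=x$. Let $Y(a)$ be the power series giving
parallel transport from the fiber at $y(a)$ to the fiber at $s_0$. We
use the same symbol for its action on tensors.

Enlarge $K$ to a Galois extension of $\Q$ over which these data are
defined. For $\tau\in\operatorname{Gal}(\Qbar/\Q)$, we write
$C',s_0',\fm',\fn',\fs_0',Y'$ and so on for their conjugates. There are
finitely many such conjugates.

\subsection{Correspondences through the center}

Let $\Gamma\subset C\times C'$ be an irreducible curve dominating both
factors. Choose a finite \'etale cover $\widetilde\Gamma$ of its
normalization on which the monodromy of $\cH\oplus\cH'$ has connected
Zariski closure. Call $\Gamma$ \emph{exceptional} if there is a flat
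isomorphism of Lie algebras $\varphi:\fn\to\fn'$ on $\widetilde\Gamma$.
By Schur's lemma there are finitely many such $\varphi$. They are
algebraic, by regularity of the connection, and are defined over
$\Qbar$ when $\Gamma$ is.

\begin{lemma}\label{lem:corr}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every flat homomorphism $\fm_\C\to\fm'_\C$ on $\widetilde\Gamma$
is a complex combination of morphisms of variations of Hodge structure.
\item If $\Gamma$ is exceptional and $\xi\in\widetilde\Gamma$ lies over
$(s_0,s_0')$, then $\varphi_\xi(\fs_0)=\fs_0'$.
\item Only finitely many exceptional curves pass through $(s_0,s_0')$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the theorem of the fixed part, the flat homomorphisms form a
rational Hodge structure. The maps between two given simple ideals form
a space of dimension at most one, which has a single type $(k,-k)$. A
nonzero such map is an isomorphism. The Hodge types of both ideals are
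symmetric about zero, so $k=0$. This proves (i).

By (i), $\varphi_\xi$ commutes with the Mumford--Tate group of
$\cA_{s_0}\times\cA'_{s_0'}$. Lift a generator $e$ of $\fs_0^{1,-1}$ to
an element $(e,e')$ of the same type in the Lie algebra of that group.
Then $e'\in\fs_0'$ and $\varphi_\xi\ad(e)=\ad(e')\varphi_\xi$. So
$\varphi_\xi(e)=e'$. The same holds in type $(-1,1)$, and these two
elements generate $\fs_0$. This proves (ii).

For (iii), consider the period map $\per$ at $s_0$, with values in the
flag variety of $\fn_{s_0}$. Its image is an irreducible germ of a
curve. The automorphisms of $\fn_{s_0}$ preserving this germ form an
algebraic group $\Sigma$. We claim that $\Sigma$ is finite.

Its Lie algebra lies in the space of elements of $\fn_{s_0}$ whose
vector fields are tangent to the germ. By analytic continuation, these
fields are tangent to the image of the whole universal cover of $C$.
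The space is therefore stable under monodromy, and is an ideal. Suppose
that it contains a simple ideal. The corresponding factor of the flag
variety then has dimension one, and the other components of $\per$ are
constant. No component is constant, since the monodromy is Zariski
dense in $M$. So $X$ would be a disc. This proves the claim.

By (i), $\varphi_\xi$ carries the period germ of $C$ onto that of $C'$.
There are thus finitely many possibilities for $\varphi_\xi$. For each
of them, the branch of $\Gamma$ at $\xi$ lies in the germ of an
analytic curve defined by $\varphi_\xi\circ\per=\per'$. This germ has
finitely many branches, which proves (iii).
\end{proof}

\subsection{Discs around the center}

For each place $p\leq\infty$ of $\Q$ we choose a radius $r_p\leq1$,
equal to $1$ for almost all $p$. For an embedding $v$ above $p$, put
\[
 \mathbb D_v=\{y(a):|a|_v<r_p\}.
\]
We require the following properties, for all $v$ and all conjugates of
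the fixed data.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item\label{D1} For finite $p$, the coefficient of $a^j$ in $y(a)$ and
$Y(a)^{\pm1}$ is bounded by $r_p^{-j}p^{j/(p-1)}$, up to a factor that
is $1$ for almost all $p$. For $p=\infty$, these series converge on a
disc of radius greater than $2r_\infty$.
\item\label{D2} For finite $p$, all points of $\mathbb D_v$ have the
same reduction in $\mathcal C$. The frame and the canonical lattice
differ there by a bounded factor, which is $1$ for almost all $p$.
\item\label{D3} Let $p$ be finite, and let $\Gamma$ be exceptional and
pass through $(s_0,s_0')$. If $\zeta\in\widetilde\Gamma(\Qbar_p)$ lies
over $(y(a),y'(a'))\in\mathbb D_v\times\mathbb D_v'$, there is a point
$\xi$ over $(s_0,s_0')$ such that, for every $\varphi$,
\[
 \varphi_\xi\,Y(a)=Y'(a')\,\varphi_\zeta .
\]
\end{enumerate}
The first two properties follow by spreading out and from the
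differential equation for $Y$. For the third, there are finitely many
curves $\Gamma$, by Lemma~\ref{lem:corr}(iii). The identity holds
between power series in a local parameter at each $\xi$. At any one
prime it therefore holds once $r_p$ is small. At almost all primes, the
completion of $\widetilde\Gamma$ has good reduction, and its finitely
many relevant points stay distinct. Then $\zeta$ lies in the residue
disc of some $\xi$, where the identity converges.

Now fix $s$, with $a=x(s)\neq0$, and write $t=t_s$. Express
$t=\sum c_j\theta_j$ and $t_0=\sum c_{0,i}\theta_{0,i}$ as in
Lemma~\ref{lem:structure}(ii). Let $L$ be a Galois number field
containing all these data. Give each embedding $v$ of $L$ into $\C$ or
$\Qbar_p$ the weight $1/[L:\Q]$, and write $\sum^*$ for weighted sums.

Call $v$ \emph{near} if $v(s)\in\mathbb D_v$ and, for finite $p$, if
also $|a|_v<r_pp^{-1/(p-1)}$. We take $h$ to be the height attached to
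the divisor $[s_0]$. The embeddings with $v(s)\in\mathbb D_v$ account
for this height up to $O(1)$. They lie above $O(dh)$ primes, since the
numerator of $a$ has norm at most $e^{O(dh)}$. Over these primes,
\begin{equation}\label{eq:primes}
 \sum_p\frac{\log p}{p-1}\ll\log dh .
\end{equation}
It follows that
\begin{equation}\label{eq:near}
 \sideset{}{^*}\sum_{v\text{ near}}\log|a|_v^{-1}\geq h-O(\log dh).
\end{equation}

The tensors $\theta_j$ are integral for the canonical lattices. This
follows from \ref{H2}, or from their special form in
Lemma~\ref{lem:structure}(ii). Their Hodge norms are polynomially
bounded at every archimedean embedding. The Hodge metric has polynomial
growth in the frame, and is bounded on the archimedean discs. In the
coordinates given by the frame we thus have
\begin{equation}\label{eq:tsize}
 h_{\mathrm{aff}}(t)\ll h+\log d,\qquad
 \sideset{}{^*}\sum_{v\text{ near}}\log^+\|t\|_v\ll\log dh ,
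\end{equation}
where $h_{\mathrm{aff}}$ is the affine logarithmic height.

\subsection{The three relations}

\begin{proposition}\label{prop:relations}
Let $v$ be near.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $v$ is archimedean, then
\begin{equation}\label{eq:arch}
 \langle t_0,Y(a)t\rangle=\lambda
\end{equation}
at $v$. Here $\lambda\in L$ has height $O(\log dh)$ and depends only on
the restriction of $v$ to $K(s)$.
\item If $v$ is finite and $\cA_{s_0}$ has bad reduction at $v$, then
\begin{equation}\label{eq:fixed}
 P(Y(a)t)=0 .
\end{equation}
\item Suppose that $v$ is finite and $\cA_{s_0}$ has good reduction at
$v$. Choose $w$ for $\cA_{s_0}$ by Lemma~\ref{lem:move}, and define
$\tau\in\operatorname{Gal}(L/\Q)$ by $w\circ v=v\circ\tau$. Put
$s'=\tau s$, $a'=\tau a$, and
\[
 t^*=\sum c_j\,\tau(\theta_j),\qquad
 t_0^*=\sum c_{0,i}\,\tau(\theta_{0,i}).
\]
There are $\Qbar_p$-linear isomorphisms $\Psi_0:\cH_{s_0}\to\cH'_{s_0'}$
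and $\Psi:\cH_s\to\cH'_{s'}$, both carrying $\fm$ to $\fm'$, such that
\begin{equation}\label{eq:Psi}
 \Psi_0t_0=t_0^*,\qquad \Psi t=t^*,\qquad \Psi_0Y(a)=Y'(a')\Psi,
 \qquad \Psi_0(\Fil^1\fs_0)\neq\Fil^1\fs_0'.
\end{equation}
In particular, at $v$,
\begin{equation}\label{eq:frob}
 \langle t_0,Y(a)t\rangle=\langle t_0^*,Y'(a')t^*\rangle .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
At an archimedean embedding, parallel transport preserves the Betti
lattice and is bounded on the disc. So the numbers
$\langle\theta_{0,i},Y(a)\theta_j\rangle$ are polynomially bounded
integers. They depend only on the restriction of $v$ to $K(s)$. This
proves (i).

For (ii), the maximal torus of the special fiber lifts to a formal
torus over the completed local ring of $\mathcal C$. By \ref{D2} we get
an analytic map
\[
 \{|z_1|=\cdots=|z_m|=1\}\times\mathbb D_v\longrightarrow\cA
\]
over $\mathbb D_v$. Pull back a de Rham class and take its coefficients
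of $dz_i/z_i$. These $m$ linear forms are horizontal, because the
source is a product. They are independent, as one sees on invariant
differentials. In each fiber their span is stable under endomorphisms,
since these preserve the formal torus.

By Lemma~\ref{lem:structure}(i), each of $\cA_{s_0}$ and $\cA_s$ is
isogenous to a product $E^m\times B$, with the torus lying in $E^m$.
The span is then $\ell\otimes\Qbar_p^m$ for a line $\ell$ in the de
Rham homology of $E$. So $\fs_0$ and $Y(a)\fs_s$ each contain a nonzero
nilpotent whose transpose has this span as its image and kills it.
Their product is zero. Proposition~\ref{prop:P}(b) gives (ii).

For (iii), parallel transport on $\mathbb D_v$ is the identification of
both fibers with the crystalline cohomology of their common reduction
\cite{BO}, \cite[Theorems~3.8 and~3.10]{Ogus}. Hence $Y(a)$ commutes
with $\rho(w)$. Let $\widehat w$ be the semilinear map that applies $w$
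to coordinates in the frame. By continuity,
$\widehat wY(a)=Y'(a')\widehat w$.

Define $\Psi_0$ and $\Psi$ to be $\widehat w\rho(w)^{-1}$ on the two
fibers. These maps are linear. By \ref{H1}, they send every Hodge
tensor $\theta$ to $\tau(\theta)$. This applies to the $\theta_j$, the
$\theta_{0,i}$ and $\Cas(\fm)$. We obtain the assertion about $\fm$ and
the three equalities in \eqref{eq:Psi}. The last relation there is the
defining property of $w$. Linear isomorphisms preserve the trace
pairing, which gives \eqref{eq:frob}.
\end{proof}

The tensor $t_0^*$ is the Casimir tensor of a simple ideal
$\fs_0^*\subset\fh(\cA'_{s_0'})_{\Qbar}$. This ideal need not be
$\fs_0'$. The triple $(\cH'_{s_0'},M',t_0^*)$ is isomorphic to
$(\cH_{s_0},M,t_0)$ over $\Qbar_p$, and hence over $\Qbar$. Let $\cO^*$
be the flat subvariety over $C'$ with fiber $M't_0^*$. By
\eqref{eq:Psi}, it contains $(s',t^*)$. The bounds \eqref{eq:tsize}
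hold for $t^*$ on the embeddings that give rise to it.

\section{The height bound}\label{sec:height}

We first state the interpolation theorem of \cite[\S2.1]{OAI}, in the
notation used here.

\begin{theorem}\label{thm:interp}
Fix an ambient dimension $n$ and a constant $c_0\geq2$. Fix also a
finite list of power series. Each is the expansion, at a fixed point of
a fixed curve over $\Qbar$, of a regular function or of an entry of a
horizontal matrix, or its inverse, for a connection nonsingular at that
point. There is a constant $c$ with the following property.

Let $d,h\geq2$, and put $\Delta=c_0d^{c_0}$ and
$\mathcal L=(1+\log h)^{c_0}$. Let $z=(a,U)\in\mathbf A^n(\Qbar)$, with
$a\neq0$. Let $f_\alpha=\sum_jf_{\alpha,j}(U)a^j$ be at most $c_0$
polynomials of degree at most $c_0$, with algebraic coefficients, in
the coordinates and in the listed series evaluated at $a$ or at $aR$,
where $R$ is one coordinate of $U$. Let $\cV$ be a set of embeddings of
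a number field containing these data. Assume the following.
\begin{enumerate}[label=\textup{(\roman*)}]
\item One has $h_{\mathrm{aff}}(z)\leq\Delta h$, and $|a|_v<1$ for
$v\in\cV$. Moreover,
\[
 \sideset{}{^*}\sum_{v\in\cV}\log|a|_v^{-1}\geq h/\Delta,\qquad
 \sideset{}{^*}\sum_{v\in\cV}\log^+\|U\|_v\leq\Delta\mathcal L .
\]
\item The polynomial $f_{\alpha,j}$ has degree at most $c_0(1+j)$ and
affine height at most $c_0(1+j+d)^{c_0}\mathcal L$.
\item At each $v\in\cV$, the series $f_\alpha(z)$ converge to zero.
There are $b_v\geq0$, with $\sum^*b_v\leq\Delta\mathcal L$, such that
for all $\alpha$ and all $k\geq0$,
\[
 \Bigl|\sum_{j\geq k}f_{\alpha,j}(U)a^j\Bigr|_v
 \leq|a|_v^k\,e^{(k+1)b_v}.
\]
\item Let $W\subset\mathbf A^n_{\Qbar}$ be an irreducible closed
subvariety containing $z$, on which $a$ is not constant. Let $D$ be a
prime divisor of its normalization above $a=0$. Then some $f_\alpha$ is
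not identically zero on the complex analytic branch at a general point
of $D$.
\end{enumerate}
Then $h\leq cd^c$.
\end{theorem}

Divide the near embeddings into classes as follows. The archimedean
ones are grouped by their restriction to $K(s)$. All finite ones at
which \eqref{eq:fixed} holds form one class. At each remaining
embedding the center has good reduction, by
Proposition~\ref{prop:relations}(ii). We group these by the restriction
of $\tau$ to $K(s)$, and call the resulting classes \emph{Frobenius
classes}. There are $O(d)$ classes in all.

To each class we attach a point and a system of equations. For the
first two sorts of class, the variables are $(a,y,u)$ and the point is
$z=(a,s,t)$. The equations are $y=y(a)$, the equations of $\cO$, and
the appropriate one of
\[
 \langle t_0,Y(a)u\rangle=\lambda,\qquad P(Y(a)u)=0 .
\]
For a Frobenius class, the variables are $(a,y,u,R,y',u')$ and the
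point is $z=(a,s,t,a'/a,s',t^*)$. The equations are $y=y(a)$,
$y'=y'(aR)$, the equations of $\cO$ and $\cO^*$, and
\begin{equation}\label{eq:frobeq}
 \langle t_0,Y(a)u\rangle=\langle t_0^*,Y'(aR)u'\rangle .
\end{equation}
In each case the equations hold at $z$ for every embedding of the
class.

\begin{proposition}\label{prop:nonidentity}
The system attached to any nonempty class satisfies condition
\textup{(iv)} of Theorem~\ref{thm:interp}.
\end{proposition}

\begin{proof}
Suppose that all the equations vanish on a branch of $W$ as in (iv).
Choose a general smooth point $q$ on this branch, with $a(q)$ small.

Consider a class of one of the first two sorts. The algebraic equations
map $W$ to $\cO$, and $W$ dominates $C$. The fundamental group of the
smooth locus of $W$ thus has Zariski dense image in $M$. Put
$b=Y(a(q))u(q)\in Mt_0$. Analytic continuation of the last equation
shows that $\langle t_0,\gamma b\rangle$ is constant, or that
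$P(\gamma b)=0$, for all $\gamma\in M$. This contradicts
Lemma~\ref{lem:stabilizer}(ii) or Proposition~\ref{prop:P}.

Now consider a Frobenius class. The function $aR$ vanishes on $D$ but
not at $z$. So $W$ dominates both $C$ and $C'$. Let
$J\subset M\times M'$ be the identity component of the Zariski closure
of its monodromy. It surjects onto both factors. Define $b$ as before,
and let $b^*\in M't_0^*$ be the value of $Y'(aR)u'$ at $q$. Continuing
\eqref{eq:frobeq} gives
\begin{equation}\label{eq:identity}
 \langle t_0,\gamma b\rangle=\langle t_0^*,\gamma'b^*\rangle
 \qquad\text{for all }(\gamma,\gamma')\in J .
\end{equation}

Let $\fn^*$ be the ideal of $\fm'$ generated by $\fs_0^*$. Apply
Lemma~\ref{lem:stabilizer} to both sides of \eqref{eq:identity}. By
part (i), the stabilizers of $t_0$ and $t_0^*$ in $J$ coincide, and so
do those of $b$ and $b^*$. By part (ii), the surjections from $J$ to
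$\Int(\fn)$ and $\Int(\fn^*)$ have the same kernel. They therefore
induce a $J$-equivariant isomorphism $\varphi_0:\fn\to\fn^*$ at the
center, which matches these stabilizers. Part (iii) then gives
\begin{equation}\label{eq:match}
 \varphi_0t_0=t_0^*,\qquad \varphi_0b=b^* .
\end{equation}

In particular $J\neq M\times M'$. So the closure of the image of $W$ in
$C\times C'$ is a curve $\Gamma$. It contains $(s,s')$, and it contains
the image $(s_0,s_0')$ of $D$. The map $\varphi_0$ extends to a flat
isomorphism $\varphi:\fn\to\fn^*$ on $\widetilde\Gamma$. By
Lemma~\ref{lem:corr}(i) it preserves Hodge types, so
$\fn^*\subset\fn'$. The dimensions are equal, so $\fn^*=\fn'$ and
$\Gamma$ is exceptional.

Lemma~\ref{lem:corr}(ii) and the first equality of \eqref{eq:match}
show that $\fs_0^*=\fs_0'$. The second equality, for $q$ varying on the
branch, gives the algebraic identity $\varphi(u)=u'$ on a component of
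$W\times_\Gamma\widetilde\Gamma$. This component is finite and
surjective over $W$. Hence there is a point
$\zeta\in\widetilde\Gamma(\Qbar)$ over $(s,s')$ with
\[
 \varphi_\zeta t=t^* .
\]

Let $v$ belong to the class, and extend it to $\Qbar$. Choose $\xi$ as
in \ref{D3}. The map $\Psi_0$ carries $\fs_0$ to $\fs_0'$, and hence
carries $\fn$ to $\fn'$. We may therefore form the automorphism
\[
 \psi=\varphi_\xi^{-1}\Psi_0
\]
of $\fn_{s_0}\otimes\Qbar_p$. It preserves $\fs_0$, by
Lemma~\ref{lem:corr}(ii). It fixes $Y(a)t$, since
\[
 \Psi_0Y(a)t=Y'(a')t^*=Y'(a')\varphi_\zeta t=\varphi_\xi Y(a)t .
\]
It is not the identity on $\fs_0$. Indeed, $\varphi_\xi$ carries
$\Fil^1\fs_0$ to $\Fil^1\fs_0'$, whereas $\Psi_0$ does not, by
\eqref{eq:Psi}. Proposition~\ref{prop:P}(a) now gives $P(Y(a)t)=0$ at
$v$. But such embeddings were placed in a separate class. This
contradiction completes the proof.
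\end{proof}

\begin{proof}[Proof of Theorem~C]
By Proposition~\ref{prop:firsttwo}, it remains to treat the points of
the third kind of one type. We may omit finitely many points, and we
may assume that $h$ exceeds a large constant multiple of $d$. By
\eqref{eq:near}, some class $\cV$ then satisfies
\[
 \sideset{}{^*}\sum_{v\in\cV}\log|a|_v^{-1}\gg h/d .
\]
We apply Theorem~\ref{thm:interp} to its system. The series involved
belong to a fixed finite list.

Condition (i) follows from \eqref{eq:tsize} and the definition of the
discs. For a Frobenius class we also use that $R=a'/a$ has height
$O(h)$ and is a unit at each $v\in\cV$.

The coefficients of $a^j$ in the fixed series have height
$O((1+j)\log(2+j))$, by the differential equations. The only constant
in the equations that depends on $s$ is $\lambda$, of height
$O(\log dh)$. This gives (ii).

For (iii), use \ref{D1}. At a finite embedding we may take
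\[
 b_v=\frac{\log p}{p-1}+c'\log^+\|U\|_v+c_p',
\]
where $c'$ is fixed and $c_p'=0$ for almost all $p$. At an archimedean
embedding, $b_v=O(1+\log^+\|U\|_v+\log^+|\lambda|_v)$ suffices. The
weighted sum of the $b_v$ is $O(\log dh)$, by \eqref{eq:primes} and
\eqref{eq:tsize}.

Condition (iv) is Proposition~\ref{prop:nonidentity}. We conclude that
$h\leq cd^c$.
\end{proof}

\section{Finiteness}\label{sec:finite}

\subsection{Counting conjugates}

We finish with the counting argument of Pila and Zannier, in the form
developed in \cite{HP16,DR}. We use the following consequence of
\cite[Corollary~7.2]{HP16}. Let $Z\subset\R^m\times\R^n$ be definable
in $\R_{\mathrm{an},\exp}$, and let $\epsilon>0$. There is a constant
$c$ with the following property. Suppose that more than $cT^\epsilon$
points of $\R^n$ occur as second coordinates of points of $Z$ whose
first coordinate is rational, of multiplicative height at most $T$.
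Then $Z$ contains a continuous definable path whose first projection is
semialgebraic and whose second projection is not constant.

\begin{proof}[Proof of Theorem~A]
There is a Shimura datum of Hodge type with the same adjoint connected
datum as $S$. The finite maps between the associated varieties are
defined over $\Qbar$, and respect special subvarieties and their
dimensions. After a finite cover, we may thus assume that $C$ carries a
family $\cA$ as in Section~\ref{sec:family}, and that $X$ is the domain
of $S$. The points in question are those with $\delta(s)\leq1$. They
are algebraic, since $C$ and the special subvarieties are defined over
$\Qbar$.

Suppose that there are infinitely many. Theorem~C applies, and with
Northcott's theorem it shows that their degrees $d$ are unbounded.

Cover $C(\C)$ by finitely many simply connected semialgebraic sets,
taking sectors at the punctures. Choose a flat integral basis on each.
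The period maps on these sets are definable in
$\R_{\mathrm{an},\exp}$, by the nilpotent orbit theorem \cite{Sch}.
They take values in an $M_\C$-orbit $\check X$ of filtrations, of
dimension $n=\dim X_M$.

For a given $s$, one of these sets contains $\gg d$ conjugates $s_1$ of
$s$ over $K$. All of them have $\delta(s_1)\leq1$. The rational tensor
$\Cas(\fh_{s_1})$ has bounded Hodge norm, and it has polynomially
bounded denominator by Proposition~\ref{prop:size}. The Hodge norms of
the flat basis and its dual are also polynomially bounded. Indeed, they
grow like a power of $\log|q|^{-1}$ in a local parameter $q$ at a
puncture, and $\log|q(s_1)|^{-1}\ll dh$. By Theorem~C, the tensor
therefore has multiplicative height at most $cd^c$ in the flat basis.

Let $\mathcal Z$ be the constructible set of pairs $(u,\Fil)$, with $u$
a complex tensor and $\Fil\in\check X$, such that $u\in\Fil^0$ and
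\begin{equation}\label{eq:tangent}
 \dim\{\eta\in\fm_\C/\Fil^0\fm_\C:\eta u\in\Fil^0\}\leq n-2 .
\end{equation}
The space in \eqref{eq:tangent} is the Zariski tangent space of the
locus where $u\in\Fil^0$. So each fiber of $\mathcal Z$ over $u$ has
dimension at most $n-2$.

The pair $(\Cas(\fh_{s_1}),\per(s_1))$ belongs to $\mathcal Z$. To see
this, represent $\eta$ by an element of $\fm^{-1,1}$. If
$\eta\Cas(\fh_{s_1})$ lies in $\Fil^0$, it is zero, because it has type
$(-1,1)$. Then $\eta$ normalizes $\fh_{s_1}\otimes\C$. This algebra
contains the grading element of the Hodge decomposition, so it contains
$\eta$. Since $\fh_{s_1}$ surjects onto $\fg'$, we obtain
\[
 \dim(\fm^{-1,1}\cap\fh_{s_1}^{-1,1})
 =\delta(s_1)-\dim X'\leq1-\dim X'\leq n-2 .
\]
The last inequality is the hypothesis $\dim X\geq3$.

Apply the counting theorem to the set of pairs $(u,s_1)$ with $u$ real
and $(u,\per(s_1))\in\mathcal Z$. For large $d$ it gives a path along
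which $s_1$ is not constant, while $u$ stays in a complex algebraic set
of dimension at most one. The periods along this path lie in an
algebraic subset of $\check X$ of dimension at most $n-1$. By analytic
continuation, so does the image of the whole universal cover of $C$.
But the Zariski closure of that image is stable under monodromy, and so
equals $\check X$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~B]
The Siegel domain of degree $g$ has rank $g$. For $g\geq3$ it is
therefore not a Lie ball, and Theorem~A applies. A fourfold of Mumford
type has $\delta=1$.
\end{proof}

\subsection{The remaining domains}

For a Lie ball, Proposition~\ref{prop:firsttwo} still bounds the points
of the first kind, and the counting argument still shows that they are
finite in number. Our proof does not cover the third kind, because
Proposition~\ref{prop:P} fails in rank two. There $\fs$ is the
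orthogonal Lie algebra of a three-dimensional subspace of the standard
module. Two such subspaces in general position are preserved by a group
of type $(\Z/2\Z)^2$ that acts faithfully on $\fs$. The automorphism
$\psi$ of Proposition~\ref{prop:nonidentity} may belong to this group
without imposing any relation. For $\cA_2$, a related problem of signs
is resolved in \cite{OAI} by auxiliary level structures and the
rationality of traces of endomorphisms.

\begin{question}
Does Theorem~A hold for every Shimura variety uniformized by a Lie ball?
\end{question}

The Zilber--Pink conjecture predicts that it does. It also predicts
finiteness for special subvarieties of higher dimension, which we have
not treated.

\end{document}
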